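\documentclass[pra,onecolumn,aps]{revtex4-1}
\usepackage{amsmath,amssymb}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\N}{\mathsf{N}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Proof of hidden long-range order in a dilute spin-orbit coupled two-dimensional Bose gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The relative phase of a dilute, weakly interacting two-dimensional Bose gas with anisotropic spin-orbit coupling is proved to have true long-range order. The result holds for the exact quantum Gibbs state in the continuum, uniformly in the volume. It extends from zero temperature to a fixed fraction of the Berezinskii-Kosterlitz-Thouless temperature scale, although there is no condensate at any positive temperature. Every anisotropic Rashba-Dresselhaus coupling is covered, as is the Raman coupling used in experiments. The proof is a variational Peierls argument in which a domain is detached, time reversed and reattached. It requires no spectral gap, reflection positivity or positive path-integral weights.
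\end{abstract}
\maketitle

\section{Introduction}

Thermal fluctuations prevent a uniform two-dimensional (2D) Bose gas from condensing~\cite{Hohenberg}, but they need not restore a discrete symmetry. Spin-orbit coupling (SOC)~\cite{Lin,Martone} supplies such a symmetry. An anisotropic coupling produces two dispersion minima related by time reversal, and in the plane-wave phase of mean-field theory the atoms choose one of them~\cite{Wang,Li}. Su \emph{et al.}~\cite{Su} predicted that this choice survives at positive temperature in 2D, as long-range order (LRO) of the relative phase of the two components. Their evidence was Bogoliubov theory, worked out for SOC along one axis, and stochastic Gross-Pitaevskii simulations.

An expansion about one plane wave contains no domain walls, so it cannot decide whether the order persists in an infinite system. Classical-field simulations by Kawasaki and Holzmann~\cite{KH} were in fact interpreted as showing only quasi LRO of the corresponding spin correlation. Moreover, domain walls carry vortices. Yi-Thomas, Long and Sau~\cite{YLS} recently found, from simulations and a variational treatment of classical effective models, that this coupling can destroy the superfluid stiffness near the Ising transition. Rigorous proofs of discrete symmetry breaking are available for reflection-positive lattice models, including classical ones with an additional continuous symmetry~\cite{FL,BCK}. They also exist for small quantum perturbations of classical lattice models~\cite{BKU,DFF}, some of which are gapless~\cite{YinLucas}. The continuum gas belongs to neither class, and we know of no proof of the prediction of Ref.~\cite{Su}.

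In this paper we prove the predicted LRO for the quantum many-body Hamiltonian with a short-range potential. The result holds for every anisotropy and up to a fixed fraction of the Berezinskii-Kosterlitz-Thouless (BKT) scale. It also covers the Raman Hamiltonian, for which Ref.~\cite{Su} anticipated similar behavior. We combine the Peierls argument~\cite{Peierls} with several known tools: the cell method~\cite{LY}, localization in Fock space~\cite{Lewin}, hole filling~\cite{Widman} and the Herbst argument~\cite{Ledoux}. The new ingredient is an operation on quantum states that removes a domain wall at a free-energy cost much smaller than the energy of the wall.

Section II defines the model, a local energy and a set of commuting Ising variables. Section III states the theorem and derives it from three lemmas. Section IV contains the conclusions, and the lemmas are proved in the Appendix.

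\section{Formulae}

We set $\hbar=m=k_B=1$ and consider two-component bosons on a torus $\mathbb{T}$ of side $L$, with the grand-canonical Hamiltonian
\begin{align}
H&=\sum_i(h_i-\mu)+\sum_{i<j}v(\rr_i-\rr_j)\,\big(g_0+g_z\sigma_z^i\sigma_z^j+g_x\sigma_x^i\sigma_x^j\big),\label{H}\\
h&=\tfrac12p^2+\kappa(p_x\sigma_x+\eta p_y\sigma_y)+\tfrac12\Omega\sigma_z,\qquad \kappa>0.
\end{align}
Here $v(\rr)=R^{-2}v_1(\rr/R)$. The function $v_1\ge0$ is continuous, radial and supported in the unit disc, with $v_1(0)>0$ and $\int v_1=1$. Two cases are treated:
\begin{itemize}
\item[(A)] $\Omega=0$, $0\le\eta<1$ and $0<g_z<g_0$. For $g_x=0$ this is the model of Ref.~\cite{Su} with the contact potential given a range $R$. In its notation $\eta=\kappa_y/\kappa_x$, $g_{0,z}=(g\pm g_{12})/2$ and $0<g_{12}<g$.
\item[(B)] $\eta=0$, $0<|\Omega|<2\kappa^2$ and $g_z=0$. This is the Raman Hamiltonian~\cite{Lin} at zero detuning, in a basis where the bare states are eigenstates of $\sigma_x$.
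\end{itemize}

Put $J=\kappa\sigma_x-i(\Omega/2\kappa)\sigma_y$ and $D=(p_x+J,p_y)$. Direct multiplication gives, in both cases,
\begin{equation}
h-E_{\min}=\D^\dagger\D,\qquad
\D=\Big(\sqrt{\tfrac{1-\eta}{2}}\,D,\ \sqrt{\tfrac{\eta}{2}}\,(\sigma_xD_x+\sigma_yD_y)\Big),
\end{equation}
where $E_{\min}=-(\kappa^2+\Omega^2/4\kappa^2)/2$. The matrix $J$ has real unit eigenvectors $e_+$ and $e_-=\sigma_ze_+$, with eigenvalues $\pm k_0$ and $k_0=(\kappa^2-\Omega^2/4\kappa^2)^{1/2}$. The zero modes of $\D$ are
\begin{equation}
u_\pm=e^{\mp ik_0x}e_\pm,\qquad u_\pm^\dagger\sigma_xu_\pm=\pm m_0,\qquad m_0=k_0/\kappa .
\end{equation}
We choose the unit of length so that $k_0=2\pi$. Time reversal $\T$ is complex conjugation followed by $-i\sigma_y$ in case (A) and by $\sigma_z$ in case (B). It preserves the kinetic and interaction energy densities, reverses $\sigma_x$, and maps $u_-$ to $u_+$.

Define $n$ by $\mu=E_{\min}+g_0n$, and let $a_\alpha=g_\alpha n$. Weak coupling means $n\to\infty$ at fixed $a_0$ and $a_z$. We assume that the gas is dilute, $nR^2\le1$, and define a small parameter $\eps$ by
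\begin{equation}
\eps^7=\frac{(1+T)\Lambda}{n}+|a_x|,\qquad \Lambda=1+\ln\frac1R,\qquad \tau=\frac{\eps}{1+T}.\label{eps}
\end{equation}
Constants $C$ may change from line to line and depend only on $\kappa,\eta,\Omega,a_0,a_z$ and $v_1$.

We use the scaled field $\psi=\hat\Psi/\sqrt n$. We write $|X|^2=X^\dagger X$, summed over components, and set $\rho=|\psi|^2$ and $\N(Y)=\int\psi^\dagger Y\psi$. Let
\begin{equation}
\A=a_0+a_z\sigma_z\otimes\sigma_z+a_x\sigma_x\otimes\sigma_x,\qquad
q[\psi](\rr)=\int d^2r'\,v(\rr-\rr')\,|\A^{1/2}\psi(\rr)\otimes\psi(\rr')|^2 .
\end{equation}
For small $\eps$ we have $C^{-1}\le\A\le C$. Up to a constant, the free energy of a state $\omega$, divided by $n$, is $F=\F+I(\mathbb T)$, where
\begin{equation}
\F=\av{\N(h_0)}-\frac Tn\,\mathcal S,\qquad h_0=\D^\dagger\D+\eps,\qquad
I(S)=\int_S\big\langle\tfrac12q[\psi]-(a_0+\eps)\rho+\tfrac12a_0\big\rangle ,
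\end{equation}
and $\mathcal S$ is the von Neumann entropy. All states are taken to have finite energy. The Gibbs state $\omega_0$ minimizes $F$, and we put $\Delta F=F(\omega)-F(\omega_0)\ge0$.

Divide the torus into unit \emph{cells} $c$, and let $\hat c$ be the $3\times3$ square centered on $c$. Distances are measured in the maximum norm. Two squares \emph{touch} if they share at least a corner. Let $P_c$ project onto the span of $u_\pm$ in $L^2(\hat c)$, and define
\begin{equation}
W_c=\gamma\,(1_{\hat c}-P_c)+\tau\,\D^\dagger1_c\D .
\end{equation}
Since $D=e^{-iJx}\,\mathbf p\,e^{iJx}$ and $e^{\pm iJx}$ is bounded, the Poincar\'e inequality allows us to fix $\gamma>0$ so that $\sum_cW_c\le\D^\dagger\D/4$ for small $\eps$. This is where $\eta<1$ is needed. The \emph{local energy} is
\begin{equation}
E(c)=\av{\N(W_c)}+I(c)+C_0\eps,\qquad E(S)=\sum_{c\subset S}E(c),
\end{equation}
with $C_0$ fixed in Lemma 1. It retains only the fraction $\tau$ of the kinetic energy, because the full kinetic energy of the thermal cloud can far exceed the energy of a domain wall.

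Finally, let $f_c$ be a fixed smooth real profile compactly supported in $c$, with $\int f_c=1$. We take it to consist of two identical disjoint bumps displaced by $1/4$ along $x$, so that $\int f_ce^{2ik_0x}=\int f_c^2e^{2ik_0x}=0$. Define
\begin{equation}
\alpha_{c\pm}=\int f_cu_\pm^\dagger\psi,\qquad \nu_{c\pm}=|\alpha_{c\pm}|^2,\qquad
s_c=\max\{-1,\min\{1,2(\nu_{c+}-\nu_{c-})\}\}.
\end{equation}
The modes $f_cu_\pm$ are mutually orthogonal. The Ising variables $s_c$ therefore commute and have a joint probability distribution in every state.

\section{Results and discussions}

Let $m_c$ denote either the polarization $\int_c\psi^\dagger\sigma_x\psi$ or the coherence $2\int_c\psi_1^\dagger\psi_2$, whose argument is the relative phase.

\medskip\noindent\textbf{Theorem.} \emph{In cases (A) and (B) there are $\eps_0>0$, $C$ and an integer $\ell$, depending only on $\kappa,\eta,\Omega,a_0,a_z,v_1$, with the following property. Let $nR^2\le1$ and $\eps\le\eps_0$, and let $L\ge20\ell$ be a multiple of $\ell$. Then the Gibbs state has density $n[1+O(\sqrt\eps)]$, and}
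\begin{equation}
\big|\av{m_c^\dagger m_{c'}}-m_0^2\big|\le C\sqrt\eps\qquad\text{\emph{for all cells }}c,c'.\label{LRO}
\end{equation}
\emph{If $T>0$, every eigenvalue of the single-particle density matrix is at most $C'L^2/\sqrt{\ln L}$, with $C'$ independent of $L$.}
\medskip

The mean polarization vanishes by symmetry, so Eq.~\eqref{LRO} expresses spontaneous breaking of time reversal. To read off the temperature range, suppose that $R\ge n^{-p}$ for a fixed $p$ and that $|a_x|$ is small. For large $n$ the hypothesis then holds whenever $T\le c_pn/\ln n$, with $c_p>0$. The BKT scale used in Ref.~\cite{Su} is $2\pi n/\ln(1/g_0)$ up to a constant factor~\cite{Prokofev}, and $g_0=a_0/n$. The theorem thus covers a fraction of that scale which stays fixed as the coupling tends to zero. We assume $T>0$ in the proof; the case $T=0$ is the limit at fixed $L$.

The first lemma says that the local energy controls the Ising variables. In all three lemmas $\eps$ is assumed small.

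\medskip\noindent\textbf{Lemma 1.} \emph{For a suitable $C_0$, every state and all nearest-neighbor cells $c,c'$ satisfy}
\begin{gather}
\Big\langle\N(W_c)+\tau\!\int_c|\nabla\psi|^2+\Big(\int_c\rho-1\Big)^2\Big\rangle+\eps\le CE(c),\label{1a}\\
\av{|m_c-m_0s_c|^2}\le CE(\hat c),\qquad \mathrm{Prob}(s_cs_{c'}\ne1)\le CE(\hat c\cup\hat c'),\label{1b}\\
\av{(\nu_{c\pm}-1)^2+\nu_{c\mp}}\le CE(\hat c)+C\av{1\mp s_c}.\label{1c}
\end{gather}

The second lemma removes domain walls. Group the cells into \emph{tiles} of side $\lambda$, where $\lambda$ is a large integer. Constants $C_\lambda$ may depend on $\lambda$, while constants $C$ do not.

\medskip\noindent\textbf{Lemma 2.} \emph{Partition $\mathbb T$ into unions of tiles $U,U_+,U_-$ with $\mathrm{dist}(U_+,U_-)\ge4\lambda$; the sets $U_\pm$ may be empty. Let $\mathcal R$ be the union of all tiles that touch $\partial U$. For $c\subset\mathcal R$ let $\varsigma_c$ be the sign of the nearer of $U_\pm$. Then every state satisfies $E(U)\le\Delta F+\mathcal B$, where}
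\begin{equation}
\mathcal B=C_\lambda E(\mathcal R)+\frac{C}{\sqrt\lambda}|\partial U|+\frac C\lambda\sum_{c\subset\mathcal R}\av{1-\varsigma_cs_c}+C\eps|U|.\label{budget}
\end{equation}

Note that the coefficient of $|\partial U|$ is small even when $U$ separates opposite domains. The third lemma bounds the cost of biasing the Gibbs state toward a rare configuration. For a union of cells $S$, let $S'$ be $S$ together with the cells touching it.

\medskip\noindent\textbf{Lemma 3.} \emph{Let $G$ be a real function of the $s_c$ with $c\subset S$, and let $|\partial G/\partial s_c|\le5$. For $0\le t\le1/\eps$, the state $\omega_t\propto e^{tG/2}\omega_0e^{tG/2}$ satisfies $\Delta F\le C\eps[\,|S|+E(S')]$, with $E$ evaluated in $\omega_t$.}

\medskip\textbf{\textit{Contours.}} Group the tiles into \emph{blocks} $B$ of side $\ell=2K\lambda$, with $K\ge2$. Let $\hat B$ be the union of $B$ and its eight neighbors. Fix $\delta<1/2$ with $\delta\ell^2\ge1$. A block has \emph{type} $\pm$ if $\sum_{c\subset\hat B}(1\mp s_c)<\delta\ell^2$, and it is \emph{bad} if it has neither type. Touching blocks cannot have opposite types.

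Let $X(S)=\sum(1-s_cs_{c'})$, summed over the nearest-neighbor pairs in $S$. Every bad block satisfies
\begin{equation}
X(\hat B)\ge\sqrt\delta\,\ell/4.\label{iso}
\end{equation}
This is clear if $X(\hat B)\ge\delta\ell^2/4$. Otherwise $\sum_{c\subset\hat B}(1-|s_c|)\le2X(\hat B)<\delta\ell^2/2$, so each sign of $s_c$ occurs in at least $\delta\ell^2/4$ cells. The isoperimetric inequality for a square grid then gives at least $\sqrt\delta\,\ell/2$ pairs with $s_cs_{c'}\le0$.

A \emph{contour} is a nonempty set $\Gamma$ of $|\Gamma|$ blocks, together with a sign $\varsigma$ on the remaining blocks that agrees on touching blocks. It \emph{occurs} if all blocks of $\Gamma$ are bad and every other block touching $\Gamma$ has type $\varsigma$. We claim that $\delta,\lambda,\ell,\eps_0$ can be chosen so that, in the Gibbs state,
\begin{equation}
\mathrm{Prob}\big((\Gamma,\varsigma)\text{ occurs}\big)\le e^{-|\Gamma|/\eps}.\label{peierls}
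\end{equation}

Let $\Gamma_d$ be the set of points within distance $d$ of $\Gamma$. For an arbitrary state put $E_k=E(\Gamma_{\ell+2k\lambda})$. Let $Y_k=\sum(1-\varsigma_cs_c)$, summed over the shell $\Gamma_{\ell+2(k+1)\lambda}\setminus\Gamma_{\ell+2k\lambda}$. Apply Lemma 2 to $U=\Gamma_{\ell+(2k+1)\lambda}$, with $U_\pm$ determined by $\varsigma$. The set $\mathcal R$ lies in that shell, so
\begin{equation}
E_k\le C_\lambda(E_{k+1}-E_k)+\Delta F+b_k,\qquad
b_k=C\Big[\frac{\ell+k\lambda}{\sqrt\lambda}+\eps(\ell+k\lambda)^2\Big]|\Gamma|+\frac C\lambda\av{Y_k}.\label{shell}
\end{equation}
Assume $\eps\ell^2\le1$. Bounding $Y_k$ by twice the area of the shell gives $b_k\le C\ell(1+k\lambda/\ell)^2|\Gamma|$. Equation~\eqref{shell} can be written as $E_k\le\theta E_{k+1}+(1-\theta)(\Delta F+b_k)$, with $\theta=C_\lambda/(1+C_\lambda)<1$. The sequence $E_k$ is bounded, and iteration yields
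\begin{equation}
E_K\le E_{K+1}\le\Delta F+C_\lambda\ell|\Gamma|.\label{apriori}
\end{equation}
Now average Eq.~\eqref{shell} over $1\le k<K$. The differences telescope, and Lemma 1 gives $\av{X(\Gamma_\ell)}\le CE_1\le CE_k$. With $Y=\sum_{k=1}^{K-1}Y_k$ we obtain, for every state,
\begin{equation}
\av G\le C_\lambda(\Delta F+|\Gamma|)+C\lambda^{-1/2}\ell|\Gamma|,\qquad G=X(\Gamma_\ell)-C_*Y/\ell .\label{transport}
\end{equation}
The constant $C_*$ is independent of $\delta$, $\lambda$ and $\ell$.

For $\ell\ge C_*$, Lemma 3 applies to $G$ with $S=\Gamma_{2\ell}$. Together with Eq.~\eqref{apriori} it gives $\Delta F(\omega_t)\le|\Gamma|$ once $\eps$ is small, depending on $\lambda$ and $\ell$. Since $\frac{d}{dt}\ln\av{e^{tG}}_{\omega_0}=\av G_{\omega_t}$, integrating Eq.~\eqref{transport} gives
\begin{equation}
\ln\av{e^{G/\eps}}_{\omega_0}\le\eps^{-1}\big(C_\lambda+C\lambda^{-1/2}\ell\big)|\Gamma|.\label{herbst}
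\end{equation}
If the contour occurs, Eq.~\eqref{iso} gives $X(\Gamma_\ell)\ge\sqrt\delta\,\ell|\Gamma|/36$. The definition of type gives $Y\le8\delta\ell^2|\Gamma|$, since each cell counted in $Y$ lies in $\hat B$ for a block $B\notin\Gamma$ touching $\Gamma$. We now fix the parameters in order. Choose $\delta$ so small that these bounds imply $G\ge\sqrt\delta\,\ell|\Gamma|/40$. Next choose $\lambda$ with $C\lambda^{-1/2}\le\sqrt\delta/80$, then $\ell$ large with $\sqrt\delta\,\ell/80\ge C_\lambda+1$, and finally $\eps_0$. Markov's inequality and Eq.~\eqref{herbst} prove Eq.~\eqref{peierls}.

\medskip\textbf{\textit{Long-range order.}} Suppose that two blocks $B_1,B_2$ have opposite types, and put $M=L/\ell$. Split the bad blocks into connected components under touching. Call a component \emph{small} if its diameter is less than $M/4$ blocks, and \emph{large} otherwise. Extend the type to a function $y=\pm1$ on all blocks.

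For a small component $\Gamma$, mark those touching pairs that meet $\Gamma$ and on which $y$ changes. Any three mutually touching blocks contain an even number of marked pairs, and some row and some column of blocks contain none. Hence every closed path contains an even number. The marked pairs are therefore the jumps of a function $y_\Gamma=\pm1$, which we normalize to $1$ outside the bounding rectangle of $\Gamma$. The product $yy_\Gamma$ is constant on $\Gamma$ and its neighbors, so $\Gamma$ occurs as a contour with one of the signs $\pm y_\Gamma$.

Each $y_\Gamma$ is constant on any large component and its neighbors. It equals $1$ there, because a large component does not fit in the rectangle. Thus $y_\infty=y\prod_{\Gamma\,\mathrm{small}}y_\Gamma$ agrees with $y$ next to the large components and jumps only on pairs that meet them. If large components exist, their union occurs as a contour with sign $y_\infty$. If none exists, $y_\infty$ is constant, and $B_1$ or $B_2$ lies in the bounding rectangle of a small component.

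There are at most $C^k$ contours of either kind with $k$ blocks. For the first kind, note that there are at most $4k/M$ components, whose starting blocks can be chosen in at most $(M^2+1)^{4k/M}\le C^k$ ways. By Eq.~\eqref{peierls}, opposite types have probability at most $\sum_{k\ge1}(Ce^{-1/\eps})^k\le C\eps$.

Lemma 2 with $U=\mathbb T$ and translation invariance give $E(c)\le C\eps$ in the Gibbs state. Equation~\eqref{1a} then gives the stated density. By Eq.~\eqref{1b}, the $s_c$ in a given $\hat B$ are all $+1$ or all $-1$ with probability at least $1-C\ell^2\eps$. As $\ell$ is now fixed, $\mathrm{Prob}(s_cs_{c'}\ne1)\le C\eps$ for \emph{arbitrary} cells $c,c'$. The first bound in Eq.~\eqref{1b} and the Schwarz inequality prove Eq.~\eqref{LRO}.

\medskip\textbf{\textit{Absence of condensation.}} This part is Hohenberg's argument~\cite{Hohenberg}. The eigenfunctions of the density matrix can be taken to be plane waves with constant spinors. Let one of them have mean occupation $xL^2$. Let $a_{\mathbf q}$ annihilate the same mode multiplied by $e^{i\mathbf q\cdot\rr}$, and put $N_{\mathbf q}=a_{\mathbf q}^\dagger a_{\mathbf q}$. The SOC is linear in momentum, so the double commutator of $H$ with $\sum_je^{i\mathbf q\cdot\rr_j}$ is $q^2N$. Bogoliubov's inequality for $a_0^\dagger a_{\mathbf q}$ reads
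\begin{equation}
\big\langle N_0N_{\mathbf q}+\tfrac12(N_0+N_{\mathbf q})\big\rangle\ge\frac{T\av{N_0-N_{\mathbf q}}^2}{q^2\av N}.
\end{equation}
Sum over $0<q<1$. The left side is $O(L^4)$, since Eq.~\eqref{1a} gives $\av{N^2}\le Cn^2L^4$. At most $O(1/x)$ momenta have $\av{N_{\mathbf q}}>xL^2/2$. Omitting them gives $x^2\ln(xL^2)\le C'$, which completes the proof of the theorem.

\section{Conclusions}

We have proved that the dilute 2D Bose gas with anisotropic or Raman SOC has true LRO of its relative phase, with an order parameter close to its mean-field value. This establishes the hidden order predicted in Ref.~\cite{Su} for the quantum gas in the thermodynamic limit. It also excludes algebraic decay of the polarization correlations in the regime of the theorem.

The constants have not been optimized, and the fraction of the BKT scale obtained is small. We have not proved a power-law lower bound on the total-phase correlations. Nor does the argument reach the critical region, so it leaves open whether the Ising and BKT transitions coincide~\cite{Su,YLS}.

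\setcounter{equation}{0}\renewcommand{\theequation}{A\arabic{equation}}
\section*{Appendix}

\textbf{\textit{Energy of a cell.}} Consider $k$ particles in a square of side $w$, with $8R\le w\le1$. Let $\mathcal K$ be the sum of their Neumann operators $-\nabla^2$, and let $V=\sum_{i<j}v_{ij}\A_{ij}$. Let $P$ project onto spatially constant wave functions with arbitrary spins.

H\"older's inequality and the Sobolev inequality $\|g\|_{2s}^2\le Cs\|g\|_{H^1}^2$ on the unit square, with $s=2+\ln(w/R)$, give $v(\cdot-\rr')\le C\Lambda(-\nabla^2+w^{-2})$. Since $\mathcal K\ge\pi^2w^{-2}(1-P)$, it follows that $(1-P)V(1-P)\le C\Lambda k^2\mathcal K$. Positivity of $V$ implies
\[
V\ge(1-\eps)PVP-\eps^{-1}(1-P)V(1-P).
\]
Here $PVP=\bar vP\sum_{i<j}\A_{ij}$ with $1-4R/w\le w^2\bar v\le1$, and replacing $P$ by $1$ costs at most $Ck^2\mathcal K$. Equation~\eqref{eps} gives $\Lambda/n\le\eps^6\tau$. Therefore
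\begin{equation}
C_1\sqrt\eps\,\tau\mathcal K+\frac Vn\ge\frac{(1-\eps)(1-4R/w)}{nw^2}\sum_{i<j}\A_{ij}\qquad\text{for }k\le\eps^{-9/4}.\label{box}
\end{equation}

We use this to bound $\mathcal V=\int_c(C_1\sqrt\eps\,\tau|\nabla\psi|^2+q/2)$ from below in the sector with $N$ particles in $c$. Interactions between different subsquares, or between different groups of particles, are nonnegative and may be dropped.

First let $N\ge n$. If $NR^2$ exceeds a large constant, divide $c$ into squares of side of order $R$ on which $v\ge1/(CR^2)$. Counting the pairs in these squares gives $\mathcal V\ge N^2/(Cn^2)$. Otherwise use squares with $1/w=\lfloor\min\{\sqrt{N/2},1/(8R)\}\rfloor$, so that $N/C\le w^{-2}\le N/2$. They contain at least $N/4$ disjoint pairs, and Eq.~\eqref{box} with $k=2$ again gives
\begin{equation}
\mathcal V\ge N^2/(Cn^2).\label{super}
\end{equation}

Next divide $c$ into squares $j$ with $1/w=\lfloor\eps\sqrt n\rfloor$. Then $\eps^{-2}\le nw^2\le4\eps^{-2}$, $R/w\le\eps$ and $w\le\eps$. Let $\rho_j$ and $\zeta_j$ be the averages of $\rho$ and $\psi^\dagger\sigma_z\psi$ over square $j$, and put
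\[
\Delta_c=w^2\sum_j\big(|\rho_j-1|+a_z|\zeta_j|\big).
\]
Let $k_*=\lceil C_2nw^2\rceil$. If a square holds $k\le k_*$ particles, Eq.~\eqref{box} bounds its contribution to $\mathcal V$ from below by $w^2[(a_0\rho_j^2+a_z\zeta_j^2)/2-C\eps]$. If $k>k_*$, form at least $k/2k_*$ groups of $k_*$ particles. For $C_2$ large this gives the lower bound $w^2(a_0+1)\rho_j$. Thus, with $\Phi(x)=\min\{x^2,|x|\}$,
\[
\mathcal V-a_0N/n+a_0/2\ge C^{-1}w^2\sum_j\big[\Phi(\rho_j-1)+a_z\Phi(\zeta_j)\big]-C\eps .
\]
The function $\Phi$ is comparable to a convex function, and $\Delta_c\le C(1+N/n)$. For $N/n$ below any fixed constant, Jensen's inequality bounds the right side from below by $\Delta_c^2/C-C\eps$. For large $N/n$, Eq.~\eqref{super} gives the same lower bound on the left side. Finally, $|\nabla\psi|^2\le C(|\D\psi|^2+\rho)$. We conclude that
\begin{equation}
\frac\tau2\int_c\av{|\D\psi|^2}+I(c)\ge C^{-1}\av{\Delta_c^2}-C\eps .
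\end{equation}
For $C_0$ large this gives $\av{\Delta_c^2}\le CE(c)$. It also gives Eq.~\eqref{1a}, because $|\int_c\rho-1|\le\Delta_c$.

\medskip\textbf{\textit{Ising variables.}} Let $Y$ be a bounded operator on $L^2(\hat c)$ with $\|Y\|\le C$ and $P_cYP_c=0$. Let $N$ count the particles in $\hat c$, and let $N_\perp$ count those outside the range of $P_c$. The block $(1-P_c)Y(1-P_c)$ acts only on the $N_\perp$ particles, and the two off-diagonal blocks have rank at most two. Hence
\begin{equation}
\av{|\N(Y)|^2}\le Cn^{-2}\av{N(N_\perp+1)}\le CE(\hat c).\label{Y}
\end{equation}
For the last step, use $NN_\perp\le18nN_\perp$ when $N\le18n$, and $N^2\le Cn^2\sum_{c'\subset\hat c}\Delta_{c'}^2$ otherwise.

Put $\sigma_*=\sigma_z$ in case (A) and $\sigma_*=1$ in case (B), so that $\gamma_*=e_+^\dagger\sigma_*e_-\ne0$. Since $\int f_cu_s^\dagger u_{s'}=\delta_{ss'}$, Eq.~\eqref{Y} applies to each of
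\[
\int_c\rho-\nu_{c+}-\nu_{c-},\qquad
\int_ce^{-2ik_0x}\psi^\dagger\sigma_*\psi-\gamma_*\alpha_{c+}^\dagger\alpha_{c-},\qquad
\nu_{c+}-\nu_{c'+},\qquad m_c-m_0(\nu_{c+}-\nu_{c-}).
\]
The integral in the second expression has modulus at most $C(\Delta_c+\eps)$, as one sees by freezing the exponential on each square $j$. Also $|\alpha_{c+}^\dagger\alpha_{c-}|^2\ge\nu_{c+}\nu_{c-}$. The first two expressions therefore give
\[
\av{d_c}\le CE(\hat c),\qquad d_c=(\nu_{c+}+\nu_{c-}-1)^2+\nu_{c+}\nu_{c-}.
\]
In small neighborhoods of $(\nu_{c+},\nu_{c-})=(1,0)$ and $(0,1)$ we have $s_c=1$ and $s_c=-1$, respectively. Outside them, $d_c\ge(1+\nu_{c+}+\nu_{c-})^2/C$. Checking these three regions gives
\[
(\nu_{c+}-\nu_{c-}-s_c)^2\le Cd_c,\qquad(\nu_{c\pm}-1)^2+\nu_{c\mp}\le C(d_c+1\mp s_c).
\]
Moreover, $s_cs_{c'}\neq1$ implies $d_c+d_{c'}+(\nu_{c+}-\nu_{c'+})^2\ge1/C$. These bounds prove Eqs.~\eqref{1b} and \eqref{1c}, and hence Lemma 1.

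\medskip\textbf{\textit{Interaction energy near a plane wave.}} Let $S$ be a union of cells, and let $\phi=e^{i\Theta}u_\pm$ on $S'$, with $\Theta$ real and smooth. Put $\xi=\psi-\phi$ and $Q(S)=\int_S\av{q[\xi]}$. We show that every state satisfies
\begin{equation}
\big|I(S)-\tfrac12Q(S)\big|\le\tfrac14Q(S)+C\int_{S'}\av{|\xi|^2+\tau|\nabla\xi|^2+\eps}.\label{compare}
\end{equation}
Expand $I(S)$ in powers of $\xi$. Since $|\phi|=1$ and $a_z\phi^\dagger\sigma_z\phi=0$, the constant term is $O(\eps|S|)$. Apart from terms with coefficients $O(\eps)$, the linear terms cancel except within distance $R\le\eps$ of $\partial S$. There we use $|\av\xi|\le1+\av{|\xi|^2}$. The terms $\xi^\dagger\xi$ are bounded by $C\int_{S'}\av{|\xi|^2}$. By the Schwarz inequality, the cubic terms are bounded by the same quantity plus $Q/4$.

There remains the anomalous term $\iint\mathcal M(\rr,\rr')\xi(\rr)\xi(\rr')$, where $|\mathcal M|\le C1_S(\rr)v(\rr-\rr')$ and spin indices are suppressed. Multiply $\xi(\rr)$ by a Lipschitz cutoff equal to $1$ on $S$ and supported in $S'$. Expand the product in normalized plane waves, with coefficients $\xi_{\mathbf p}$. The term becomes $\sum_{\mathbf p}B_{\mathbf p}\xi_{\mathbf p}$, with $B_{\mathbf p}$ linear in $\xi$, and
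\[
|\av{B_{\mathbf p}\xi_{\mathbf p}}|\le(1+\tau p^2)\av{|\xi_{\mathbf p}|^2}+\av{|B_{\mathbf p}|^2}+\frac{[B_{\mathbf p},B_{\mathbf p}^\dagger]}{\tau(1+p^2)} .
\]
The first two terms sum to at most $C\int_{S'}\av{|\xi|^2+\tau|\nabla\xi|^2}$. The last sums to
\[
\frac1{n\tau}\int d^2r'\,\big(\mathcal M(\cdot,\rr'),(1-\nabla^2)^{-1}\mathcal M(\cdot,\rr')\big)\le\frac{C\Lambda|S'|}{n\tau}\le C\eps|S'|,
\]
because the Green function has a logarithmic singularity. This proves Eq.~\eqref{compare}.

\medskip\textbf{\textit{Auxiliary ideal gas.}} Let $b$ be a scaled Bose field on $U$, in the Gibbs state of $h_0$ with Dirichlet boundary conditions. It minimizes $\F$ on $U$, and we call the minimum $\F_U$. The operator $h_0$ is a covariant Laplacian with a unitary connection, plus a bounded potential. The diamagnetic inequality~\cite{HSU} bounds the norm of its heat kernel by $e^{Ct}$ times the free scalar kernel. Using $h_0\ge\eps$ for $t>1$, we get $\mathrm{tr}\,e^{-th_0}(\rr,\rr)\le C(1+1/t)e^{-\eps t}$. Summing over $t=k/T$, $k\ge1$, gives
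\begin{equation}
\av{|b(\rr)|^2}\le\frac{CT}{n}\Big[\frac1\eps+\ln\Big(1+\frac T\eps\Big)\Big]\le C\eps,\label{thermal}
\end{equation}
where we used $1+T\le n\le R^{-2}$. The same bound holds at temperature $4T$.

For $x>0$ we have $(1+\tau x)/(e^{x/T}-1)\le2/(e^{x/2T}-1)$. By the min-max principle, any $h'\ge h_0/2$ on $U$ therefore satisfies
\begin{equation}
\mathrm{Tr}\,\frac{1+\tau h'}{e^{h'/T}-1}\le C\eps n|U|.\label{trace}
\end{equation}
In particular $\tau\int\av{|\nabla b|^2}\le C\eps|U|$.

Let $S_d$ be the set of points within distance $d$ of $\partial U$, and put $W=\sum_{c\subset U\setminus S_2}W_c$. Then $h'=h_0-2W\ge h_0/2$ and $W\le C(1+\tau h')$. The minimum of $\F-2\av{\N(W)}$ is attained in the Gibbs state of $h'$, in which Eq.~\eqref{trace} bounds $\av{\N(W)}$. Hence every state of a Dirichlet field on $U$ satisfies
\begin{equation}
\F\ge\F_U+2\av{\N(W)}-C\eps|U|.\label{gain}
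\end{equation}

\medskip\textbf{\textit{Removal of a domain wall.}} We prove Lemma 2 by constructing trial states from the given state $\omega$. The constants in $\mathcal B$ may increase from line to line.

\emph{Step 1: measuring the phase.} Consider each tile of $U$ that has an edge on $\partial U$. In its central square of side $\lambda/2$, choose the cell $c$ with the smallest $\av{1-\varsigma_cs_c}$. Make a heterodyne measurement of $\alpha=\alpha_{c\varsigma_c}$, with outcome $Z$, and prepare that mode in the coherent state of amplitude $Z$. Record only which of $\lceil1/\eps\rceil$ equal sectors contains $\arg Z$, and let $\theta$ be the midpoint of that sector.

Let $\omega_z$ be the state conditioned on the full record $z$, and let a bar denote the average over $z$. The state $\overline{\omega_z}$ is obtained from $\omega$ by random Gaussian displacements, which add one particle on average to each measured mode. It agrees with $\omega$ outside the measured cells, and its entropy is at least that of $\omega$. Conditioning lowers the mean entropy by at most $\ln\lceil1/\eps\rceil$ per mode. Hence
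\begin{equation}
\overline{\F(\omega_z)}\le\F(\omega)+C\eps|U|.\label{measure}
\end{equation}
The measurement can be represented by $Z=\alpha+\tilde\alpha^\dagger$, where $\tilde\alpha$ is an auxiliary mode in its vacuum and $[\tilde\alpha,\tilde\alpha^\dagger]=[\alpha,\alpha^\dagger]=\|f_c\|_2^2/n$. The moments of $Z$ are the antinormally ordered moments of $\alpha$. Using $(|Z|-1)^2\le(|Z|^2-1)^2$, we find
\begin{equation}
\av{|\alpha-e^{i\theta}|^2}\le C\av{(\nu_{c\varsigma_c}-1)^2}+C\eps.\label{phase}
\end{equation}

\emph{Step 2: classical fields.} The boundary $\partial U$ consists of $|\partial U|/\lambda$ tile edges $j$. Each inherits a sign $\varsigma_j$ and a phase $\theta_j$ from its tile in $U$. Let $\Sigma_j$ be the strip of half-width $3$ along edge $j$, shortened by $3\sqrt\lambda$ at each end. Choose smooth functions $\varphi_j$ equal to $1$ on $\Sigma_j$ and supported within distance $\sqrt\lambda$ of it, with first and second derivatives $O(\lambda^{-1/2})$. Their supports are disjoint. Choose also smooth functions $G_\pm$ equal to $1$ within distance $\lambda/4$ of $U_\pm$ and to $0$ beyond $\lambda/2$, with derivatives $O(1/\lambda)$. Put
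\[
\phi=e^{i\sum_j\theta_j\varphi_j}(G_+u_++G_-u_-),\qquad \phi'=e^{i\sum_j\varsigma_j\theta_j\varphi_j}u_+,\qquad\xi=\psi-\phi .
\]
Within distance $\lambda/4$ of $U_+$ we have $\phi'=\phi$, and within distance $\lambda/4$ of $U_-$ we have $\phi'=\T\phi$. Both $\D\phi$ and $\D\phi'$ are supported in $S_{\lambda/2}$, and
\begin{equation}
\|\D\phi\|_{H^1}^2+\|\D\phi'\|_{H^1}^2\le C\lambda^{-1/2}|\partial U|.\label{classical}
\end{equation}

We next show that
\begin{equation}
\overline{\int_{S_3}\av{|\xi|^2+\tau|\nabla\xi|^2}_{\omega_z}}\le\mathcal B.\label{small}
\end{equation}
The gradient term is bounded by Eq.~\eqref{1a}. The same equation handles $S_3\setminus\bigcup_j\Sigma_j$, which is covered by $C\sqrt\lambda$ cells per edge. On $\Sigma_j$, with $c$ the measured cell and $\varsigma=\varsigma_j$, write
\[
\xi=(\psi-\alpha_{c+}u_+-\alpha_{c-}u_-)+\alpha_{c,-\varsigma}u_{-\varsigma}+(\alpha_{c\varsigma}-e^{i\theta_j})u_\varsigma .
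\]
The field on $\Sigma_j$ commutes with $Z$ and $Z^\dagger$, so the average can be computed in $\omega$ with the auxiliary vacuum. Comparing the projections $P_{c'}$ on overlapping squares bounds the contribution of the first term by $C_\lambda\sum_{c'}\av{\N(W_{c'})}$. Here $c'$ runs over the two tiles adjacent to edge $j$. By Eqs.~\eqref{1c} and \eqref{phase}, the other two terms contribute at most $C\lambda[E(\hat c)+\av{1-\varsigma s_c}]$. By the choice of $c$, the quantity $\av{1-\varsigma s_c}$ is at most $C\lambda^{-2}$ times its sum over the tile. This proves Eq.~\eqref{small}.

\emph{Step 3: detaching and reversing.} Fix $z$. We write $\F[\cdot]$ for the value of $\F$ in the reduced state of a field. Choose Lipschitz functions with $\chi_\pm^2+\tilde\chi_\pm^2=1$, such that $\chi_\pm=1$ on $U_\pm$ and $\tilde\chi_\pm=1$ beyond distance $1$ from $U_\pm$. Put $\chi=\chi_++\chi_-$. Take two independent copies $b_\pm$ of the auxiliary gas, and define
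\[
\xi_\pm=\chi_\pm\xi+\tilde\chi_\pm b_\pm\quad\text{on }U\cup U_\pm,\qquad
\beta=\tilde\chi_+\tilde\chi_-\xi-\chi_+b_+-\chi_-b_-\quad\text{on }U .
\]
This transformation is pointwise orthogonal, and hence is implemented by a unitary on Fock space. Each output satisfies Dirichlet conditions on its domain. Cross terms between different inputs have zero expectation. For each input $X$, its coefficients $O_i$ satisfy $\sum_iO_i^2=1$, so that
\[
\sum_i|\D(O_iX)|^2\le|\D X|^2+C\sum_i|\nabla O_i|^2|X|^2 .
\]
Subadditivity of the entropy and Eq.~\eqref{thermal} now give
\begin{equation}
\F[\xi_+]+\F[\xi_-]+\F[\beta]\le\F[\xi]+2\F_U+C\int_{S_1}\av{|\xi|^2}+C\eps|U|.\label{split}
\end{equation}

Form the product of the reduced state of $\xi_+$ and the time-reversed reduced state of $\xi_-$. This is a valid state, because the antiunitary map acts on a whole factor of a product. Time reversal does not change $\F[\xi_-]$. Choose Lipschitz functions with $\vartheta_+^2+\vartheta_-^2=1$, such that $\vartheta_-=1$ within distance $3$ of $U_-$ and $\vartheta_+=1$ beyond distance $4$. Recombine the fields as
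\[
\xi'=\vartheta_+\xi_++\vartheta_-\T\xi_-\quad\text{on }\mathbb T,\qquad \beta'=-\vartheta_-\xi_++\vartheta_+\T\xi_-\quad\text{on }U .
\]
Where $\vartheta_\pm$ vary, both inputs are purely thermal. The same argument therefore gives $\F[\xi']+\F[\beta']\le\F[\xi_+]+\F[\xi_-]+C\eps|U|$. We have $\F[\beta']\ge\F_U$, and Eq.~\eqref{gain} applies to $\beta$, which equals $\xi$ on $U\setminus S_1$. The large terms $\F_U$ cancel exactly, leaving
\begin{equation}
\F[\xi']\le\F[\xi]-2\Big\langle\int\xi^\dagger W\xi\Big\rangle+C\int_{S_1}\av{|\xi|^2}+C\eps|U|.\label{free}
\end{equation}
Here $2\av{\int\xi^\dagger W\xi}\ge\av{\N(W)}_{\omega_z}-\|\D\phi\|_2^2$, and $\overline{\av{\N(W)}_{\omega_z}}\ge\av{\N(W)}_\omega$.

\emph{Step 4: the trial state.} Let $\omega_z'$ be the state of $\psi'=\phi'+\xi'$. Displacements preserve the entropy. Apart from terms bounded by Eq.~\eqref{classical}, the displacements $\psi\to\xi$ and $\xi'\to\psi'$ change $\int\av{|\D\psi|^2}$ by
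\begin{equation}
-2\,\mathrm{Re}\int(\D\phi)^\dagger\D\av\psi+2\,\mathrm{Re}\int(\D\phi)^\dagger\D(\chi\av\xi).\label{cross}
\end{equation}
For any test function $g\in H^1$,
\[
\Big|\int g^\dagger\D\av\psi\Big|\le C\|g\|_{H^1}^2+C\sum_{c:\ \hat c\,\cap\,\mathrm{supp}\,g\ne\emptyset}\av{\N(W_c)} .
\]
To see this, insert a smooth partition of unity subordinate to the squares $\hat c$, subtract the zero mode $P_c\av\psi$ on each square, and integrate by parts. Taking $g=\D\phi$ and $g=\chi\D\phi$, and using Eqs.~\eqref{classical} and \eqref{small}, we bound the average of Eq.~\eqref{cross} by $\mathcal B$.

The displacements also change the term $\eps\int\av{|\psi|^2}$. The two changes cancel on $U_\pm$. On $U$ their average sum is at most $C\eps[\,|U|+E(\mathcal R)]$, since $\phi$ and $\av{\xi'}$ vanish on $U\setminus\mathcal R$. Combining these bounds with Eqs.~\eqref{measure} and \eqref{free} gives
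\begin{equation}
\overline{\F(\omega_z')}\le\F(\omega)-\av{\N(W)}_\omega+\mathcal B.\label{kinetic}
\end{equation}

It remains to bound the interaction energy, which on average is unchanged outside $U\cup S_2$. In any disc of radius $R$, the field $\xi'$ is, up to time reversal, $\chi\xi$ plus an independent thermal field of density at most $C\eps$. Wick's theorem for the thermal part gives
\[
\int_{U\cup S_2}\av{q[\xi']}\le4\int_{S_2}\av{q[\xi]}+C\eps\int_{S_3}\av{|\xi|^2}+C\eps|U|.
\]
Apply Eq.~\eqref{compare} to $\omega_z$ on the parts of $S_2$ near $U_+$ and near $U_-$. Together with Eq.~\eqref{small} and $I(S_2)\le E(\mathcal R)$, it bounds the average of the right side by $\mathcal B$. Apply Eq.~\eqref{compare} again, now to $\omega_z'$ and $\phi'$ on $U\cup S_2$. It shows that the new value of $I(U\cup S_2)$ is at most $\mathcal B$ on average. Hence
\[
F(\omega_0)\le\overline{F(\omega_z')}\le F(\omega)-\av{\N(W)}-I(U\cup S_2)+\mathcal B\le F(\omega)-E(U)+\mathcal B .
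\]
The last step uses $|I(c)|\le CE(c)$ on $S_2\subset\mathcal R$, which follows from Eq.~\eqref{1a}. This proves Lemma 2.

\medskip\textbf{\textit{Biased states.}} Put $A=e^{tG/2}$ and $\mathcal Z=\av{A^2}_{\omega_0}$. The state $\tilde\omega=\omega_0^{1/2}A^2\omega_0^{1/2}/\mathcal Z$ has the same spectrum, and thus the same entropy, as $\omega_t$. It satisfies $\tilde\omega\le\|A\|^2\omega_0/\mathcal Z$, so its entropy relative to $\omega_0$ is at most $\ln(\|A\|^2/\mathcal Z)\le Ct|S|$. Its energy is $\av{AHA^{-1}}_{\omega_t}$. Therefore
\begin{equation}
\Delta F(\omega_t)\le\frac{CTt}{n}|S|+\frac1n\big|\av{AHA^{-1}-H}_{\omega_t}\big|.\label{tilt}
\end{equation}
The first term is at most $C\eps|S|$.

The operator $H/n$ is an integral of constant multiples of $O^\dagger O$. Here $O$ is $\D\psi(\rr)$, $\psi(\rr)$, or $\A^{1/2}\psi(\rr)\otimes\psi(\rr')$, the last with weight $v$. We have $AO^\dagger OA^{-1}=O_-^\dagger O_+$, where $O_\pm=A^{\pm1}OA^{\mp1}$. Only terms located in $S'$ are affected.

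Split $\psi$ into the smooth modes $f_cu_\pm$ and a remainder that commutes with $A$. Removing one particle from such a mode changes $G$ by $O(1/n)$. Conjugation therefore multiplies each monomial of $O$ on the left by an operator $1+O(t/n)$, and leaves monomials without these modes unchanged. It follows that
\[
\int\av{|O_\pm-O|^2}\le C(t/n)^2\sum_{c\subset S'}\Big\langle1+\Big(\int_c\rho\Big)^2\Big\rangle .
\]
Applied in $\omega_0$, this bound shows that $\omega_t$ has finite energy. In $\omega_t$, Eq.~\eqref{1a} bounds the sum by $C[\,|S|+E(S')]$. It also bounds $\int_{S'}\av{|O|^2}$ by $C\tau^{-1}[\,|S|+E(S')]$. By the Schwarz inequality, the second term of Eq.~\eqref{tilt} is at most $Ct(n\tau)^{-1}[\,|S|+E(S')]$. Since $t/(n\tau)\le\eps$, Lemma 3 follows.

\end{document}
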